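\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\def\P{\mathbb{P}}
\newcommand\HH{\mathbb{H}}
\newcommand\ind{\mathbf{1}}
\newcommand\e{\varepsilon}
\newcommand\bL{\overline{L}}
\newcommand\cW{\mathcal{W}}
\newcommand\cE{\mathcal{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\title{One force, one solution for the Burgers equation with heavy-tailed forcing in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the inviscid Burgers equation on $\R^d$, driven by impulses at the points of a homogeneous space-time Poisson process. For $d=1$ and impulses of unit size, Bakhtin, Cator and Khanin proved that each mean velocity corresponds to a unique stationary solution, which attracts the others. Their argument is planar, and whether this `one force--one solution principle' holds for $d\geq2$ has remained open. We prove it in every dimension when the sizes of the impulses have a power-law tail of index $\alpha\in(d+1,2+3d/2)$. On any bounded set, a solution started far enough in the past is exactly equal to the stationary one. The proof goes through the dual system of action minimisers. We show that these coalesce because, at every scale, there is a chance bounded away from zero that one large impulse catches all of them. We also establish, in the same range of $\alpha$, the fluctuation exponent $(d+2)/(2\alpha-d)$ and the wandering exponent $(\alpha+1)/(2\alpha-d)$ predicted in the physics literature.
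\end{abstract}

\section{Introduction}\label{s:intro}

This article concerns the long-time behaviour of the randomly forced inviscid Burgers equation on the whole of $\R^d$. In terms of the potential $U$ of the velocity field $u=\nabla U$, it reads
\begin{equation}\label{HJ}
\partial_tU+\tfrac12|\nabla U|^2=-F,
\end{equation}
where $F$ is homogeneous in space and time. The equation is a model both of pressureless turbulence and of a growing interface. The central question in its ergodic theory is the \emph{one force--one solution principle}: once the mean velocity is prescribed, the initial condition should be forgotten, so that the present state is a function of the past of the forcing. This was proved on the circle by E, Khanin, Mazel \& Sinai (\cite{EKMS}), on tori of any dimension by Iturriaga \& Khanin (\cite{IK}), and on the line by Bakhtin, Cator \& Khanin (\cite{BCK}). Bakhtin \& Khanin (\cite{BK}) conjectured that it holds on $\R^d$ for every $d$.

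For a probabilist, this is a question about coalescence. The solution at a given point is read off from a path, traced backwards in time, that minimises an action. We call this path a \emph{lineage}. The initial condition is forgotten if the lineages of different points merge. On the line, they are forced to do so by a lack of room, and in higher dimensions that reason disappears. A similar difficulty arises in spatial population genetics, where Berestycki, Etheridge \& V\'eber (\cite{BEV}) showed that it is removed by heavy tails. In their model, ancestral lineages coalesce in every dimension, without having to find one another, because events large enough to catch them occur at every scale. Our aim is to carry this mechanism over to (\ref{HJ}).

\subsection{The Burgers equation with Poisson forcing}

We use the model of \cite{B13,BCK}, with impulses of random size. Let $\nu$ be a finite measure on $(0,\infty)$, and let $\Pi$ be a Poisson point process on $\R\times\R^d\times(0,\infty)$ with intensity $dt\otimes dx\otimes\nu(dw)$. A point $(r,x,w)\in\Pi$ is an \emph{impulse} of size $w$, located at $(r,x)$. The action of an absolutely continuous path $\gamma:[s,t]\to\R^d$ is
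$$
A(\gamma):=\frac12\int_s^t|\dot\gamma(r)|^2\,dr-\sum_{(r,x,w)\in\Pi}w\,\ind_{\{r\in[s,t),\ \gamma(r)=x\}}.
$$
We write $A(s,y;t,x)$ for the least action of a path from $(s,y)$ to $(t,x)$. The solution of (\ref{HJ}) started from $W$ at time $s$ is defined by the Lax--Oleinik formula
$$
S^{s,t}W(x):=\inf_{y\in\R^d}\big\{W(y)+A(s,y;t,x)\big\}.
$$
A function $U$ on $\R\times\R^d$ is a \emph{global solution} if $U(t,\cdot)=S^{s,t}U(s,\cdot)$ for all $s<t$. The potentials with mean velocity $v\in\R^d$ form the set
$$
\HH_v:=\big\{W\in C(\R^d):\ W(x)-v\cdot x=o(|x|)\text{ as }|x|\to\infty\big\}.
$$
Finally, a path $\gamma:(-\infty,t]\to\R^d$ is a \emph{one-sided minimiser with velocity $v$} if each of its finite segments minimises the action between its end points, and $\gamma(r)/r\to v$ as $r\to-\infty$.

\subsection{Main results}

In one dimension, the result of \cite{BCK} has been extended to kick forcing and to positive viscosity (\cite{B16,BL,DGR}). The proofs use the ordering of paths on the line or other one-dimensional structure. In particular, coalescence in \cite{BCK} follows the planar argument of Licea \& Newman (\cite{LN}). For $d\geq2$ much less is known. Hoang \& Khanin (\cite{HK}) treat potentials that confine the minimisers, and so are not homogeneous. With positive viscosity, Kifer (\cite{Kif}) treats weak forcing in $d\geq3$, and Dunlap (\cite{Dun}) proves existence of stationary solutions for $d\leq3$. In the related setting of nearest-neighbour first-passage percolation, results in general dimension either stop short of coalescence (\cite{BDH}) or assume unproved properties of the model (\cite{Ale23}). To our knowledge, the principle has not been established for any non-trivial homogeneous forcing of the inviscid equation on $\R^d$ with $d\geq2$.

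We assume throughout that $d\geq1$ and that, for some $c_-,c_+>0$,
\begin{equation}\label{tail}
c_-w^{-\alpha}\leq\nu([w,\infty))\leq c_+w^{-\alpha}\quad\text{for }w\geq1,\qquad d+1<\alpha<2+\frac{3d}2.
\end{equation}
Our main results are the next two theorems.

\begin{theorem}\label{t:1F1S}{\bf (One force, one solution)}
Fix $v\in\R^d$. There is a function $U_v$ on $\R\times\R^d$, determined by $\Pi$, with the following properties.
\begin{enumerate}
\item Almost surely, $U_v$ is a global solution and $U_v(t,\cdot)\in\HH_v$ for every $t$. Its increments commute with space-time translations of $\Pi$, so that $\nabla U_v$ is stationary in space and time.
\item Almost surely, for every $W\in\HH_v$ and every bounded $B\subset\R\times\R^d$, the function $(t,x)\mapsto S^{s,t}W(x)-U_v(t,x)$ is constant on $B$ for all sufficiently negative $s$.
\item Let $V$ be a random global solution, possibly defined on a larger probability space. Suppose that $V(-n,\cdot)-V(-n,0)$ takes values in $\HH_v$ and has the same law for all integers $n\geq0$. Then $V-U_v$ is almost surely constant.
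\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:coal}{\bf (Coalescence)}
Fix $v\in\R^d$. Almost surely, every point of $\R\times\R^d$ is the end point of a one-sided minimiser with velocity $v$, and any two one-sided minimisers with velocity $v$ coincide at all sufficiently negative times.
\end{theorem}

\begin{rmk}
By stationarity, the second statement of Theorem~\ref{t:1F1S} also describes the forwards evolution. For $W\in\HH_v$, the restriction of $S^{0,t}W-S^{0,t}W(0)$ to any ball converges in total variation, as $t\to\infty$, to that of $U_v(0,\cdot)-U_v(0,0)$.
\end{rmk}

\begin{rmk}
The constant $c_-$ may be arbitrarily small. Thus any light-tailed Poisson forcing satisfies the principle once an arbitrarily low density of heavy-tailed impulses is added to it. We do not settle the case of light tails themselves, or that of the smooth forcings for which the conjecture of \cite{BK} is formulated.
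\end{rmk}

To explain the range of $\alpha$, set
$$
\beta:=\alpha-\frac d2,\qquad\chi:=\frac{d+2}{2\alpha-d},\qquad\xi:=\frac{1+\chi}2=\frac{\alpha+1}{2\alpha-d}.
$$
Over a time $t$, an impulse of size $w$ is worth a detour of length $\sqrt{wt}$. The expected number of such impulses within reach is of order $t(wt)^{d/2}w^{-\alpha}=(t^\chi/w)^\beta$. This suggests that the action fluctuates by $t^\chi$ and that minimisers wander by $t^\xi$. The condition on $\alpha$ in (\ref{tail}) says that $1/2<\chi<1$.

These exponents were predicted by Zhang (\cite{Zha}) and Krug (\cite{Kru}); see also Biroli, Bouchaud \& Potters (\cite{BBP}). The rigorous results that we know of concern either tails so heavy that the energy grows superlinearly (\cite{HM,AL}), or polymers whose disorder vanishes as their length grows (\cite{DZ,BT2}). Here the action has a linear leading term, produced by the small impulses, and $t^\chi$ is a correction to it. We prove the prediction, with no logarithmic loss, as a step towards Theorem~\ref{t:1F1S}. Let $A_t:=A(0,0;t,0)$, and let $D_t$ be the greatest distance from the origin reached by a minimiser from $(0,0)$ to $(t,0)$.

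\begin{theorem}\label{t:exp}{\bf (Exponents)}
There is $\mu\in(0,\infty)$ such that, for every $\beta'\in(0,\beta)$ and some $C=C(\beta')$,
$$
\P\big[|A_t+\mu t|>\lambda t^\chi\big]\leq C\lambda^{-\beta'}\qquad\text{for all }t,\lambda>0.
$$
The family $(D_t/t^\xi)_{t\geq1}$ is tight. Both scales are attained: for every $\lambda\geq1$,
$$
\inf_{t\geq1}\P\big[A_t+\mu t<-\lambda t^\chi,\ D_t>\lambda t^\xi\big]>0.
$$
\end{theorem}

The idea that we take from \cite[Lemma~5.3]{BEV} is to show that, with a probability which does not depend on the scale, one large event catches the lineages. Here the event is an impulse whose size is a large multiple of $t^\chi$. In \cite{BEV} the lineages are Markovian, and one simply tries again after each failure. Ours are optimisers, which see the entire past, and so two further ingredients are needed. We must show that the combined effect of all the smaller impulses fluctuates by no more than $t^\chi$. This is done in Lemma~\ref{l:squares}, the main new estimate. We must also confine the lineages to distance $t^\xi$, which we do by adapting Newman's straightness argument (\cite{New,HN}). Ergodicity then takes the place of repeated attempts.

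The remaining sections proceed as follows. In \S\ref{s:dual} we reverse time and give conditions on the lineages under which the solution forgets its initial condition. Theorem~\ref{t:exp} is proved in \S\ref{s:exp}, together with a version that is uniform in the end points. In \S\ref{s:coal} we show that the lineages are caught, and deduce Theorems~\ref{t:1F1S} and~\ref{t:coal}.

\section{Lineages and duality}\label{s:dual}

\subsection{Notation and symmetries}

It is convenient to let time increase into the past. We therefore replace $\Pi$ by its image under $t\mapsto-t$, which has the same law, and return to the original direction only at the end of \S\ref{s:coal}. Constants $c,C$ are positive, depend only on $d$, $\nu$ and any exponent that has been fixed, and may change from line to line. Since $\nu$ is finite, $\bar\nu(w):=\nu([w,\infty))$ satisfies $\bar\nu(w)\leq C\min(w^{-\alpha},w^{-d})$ for all $w>0$. The probability space is complete, so that suprema over end points and paths are measurable.

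For a path $\gamma:[s,t]\to\R^d$, let $w_1\geq w_2\geq\cdots$ be the sizes of the finitely many impulses that it visits at times in $(s,t]$, followed by zeros. Put
$$
I(\gamma):=\frac12\int_s^t|\dot\gamma|^2,\qquad H(\gamma):=\sum_iw_i-I(\gamma),\qquad\|\gamma\|:=\Big(\sum_iw_i^2\Big)^{1/2}.
$$
For $p=(s,x)$ and $q=(t,y)$ with $s<t$, let $L(p,q)=L(s,x;t,y)$ be the supremum of $H$ over paths from $p$ to $q$. Thus $L$ is minus the least action. A path that attains the supremum is a \emph{geodesic}. For any $p'$ at an intermediate time,
\begin{equation}\label{super}
L(p,q)\geq L(p,p')+L(p',q),
\end{equation}
with equality if $p'$ lies on a geodesic from $p$ to $q$. A \emph{loop} is a path from $(0,0)$ to $(t,0)$, and we write $L(t):=L(0,0;t,0)\geq0$. Finally, set
$$
\bL(p,q):=L(p,q)+\frac{|y-x|^2}{2(t-s)}.
$$

For any deterministic continuous $\pi:\R\to\R^d$, the \emph{shear} $(r,x,w)\mapsto(r,x-\pi(r),w)$ preserves the law of $\Pi$. If $\pi$ is affine, it follows that the field $\bL(s,x+\pi(s);t,y+\pi(t))$ has the same law as $\bL(s,x;t,y)$. In particular, $\bL(s,x;t,y)$ is distributed as $L(t-s)$.

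We use the Mecke formula (\cite[Chapter~4]{LP}): for $f\geq0$,
$$
\E\sum_{z_1,\ldots,z_N\in\Pi\ \mathrm{distinct}}f\big(z_1,\ldots,z_N,\Pi\setminus\{z_1,\ldots,z_N\}\big)=\int\E f(z_1,\ldots,z_N,\Pi)\,dz_1\cdots dz_N,
$$
where $dz$ is the intensity of $\Pi$. It will be combined with the following integral. Given $0<t_1<\cdots<t_N<t$ and $x_1,\ldots,x_N\in\R^d$, let $\pi$ be the polygonal loop with vertices $(t_i,x_i)$. Discard the contribution of the last segment to $I(\pi)$, and integrate over the $x_i$ and then over the $t_i$. For $\theta>0$ this gives
\begin{equation}\label{gauss}
\int e^{-\theta I(\pi)}\prod_{i=1}^Ndt_i\,dx_i\leq\frac{\big((2\pi/\theta)^{d/2}\,\Gamma(1+d/2)\,t^{1+d/2}\big)^N}{\Gamma(N(1+d/2)+1)}\leq\Big(\frac{Ct^{1+d/2}}{\theta^{d/2}N^{1+d/2}}\Big)^N,
\end{equation}
where $2\pi$ is of course the usual constant.

\begin{lemma}\label{l:exist}
Almost surely, the following hold. Any two points with distinct times are joined by a geodesic. Geodesics are polygonal, with vertices at impulses, and those whose end points lie in a given bounded set stay in a bounded set. The geodesic between two impulses is unique.
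\end{lemma}

\noindent{\bf Proof of Lemma \ref{l:exist}.}
Fix $t,\sigma>0$ and let $a_N:=c\sigma N^{-1-1/d}$, with $c$ chosen so that $\sum_Na_N=\sigma$. Suppose that a loop has $\sum_iw_i>\sigma$ and $I(\gamma)\leq8\sigma$. For some $N$, it visits $N$ impulses of size greater than $a_N$, and the polygonal loop through them has $I\leq8\sigma$. By the Mecke formula and (\ref{gauss}) with $\theta=N/\sigma$, such a loop exists with probability at most
$$
\sum_{N\geq1}\Big(Ca_N^{-d}\,e^8\,\frac{t^{1+d/2}\sigma^{d/2}}{N^{1+d}}\Big)^N\leq\sum_{N\geq1}\big(Ct^{1+d/2}\sigma^{-d/2}\big)^N.
$$
The Borel--Cantelli Lemma along $\sigma=2^j$ shows that $\sum_iw_i-I(\gamma)/4$ is a.s. bounded above over all loops. The same holds for paths from $(-n,0)$ to $(n,0)$, for every integer $n\geq1$.

A path with end points in a bounded set $B$ can be extended to such a path at a bounded cost in $I$. Hence $H(\gamma)\leq C_B-3I(\gamma)/4$ for a finite random $C_B$. If $\gamma$ does at least as well as the straight segment, then $I(\gamma)$ times the duration of $\gamma$ is bounded, and so $\gamma$ stays in a bounded set. This set contains finitely many impulses. Straightening a path between the impulses that it visits strictly decreases $I$ unless the path is already polygonal. This proves all but the last assertion.

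Consider two different finite sequences of impulses with the same first and last terms. Some impulse belongs to only one of them. As a function of its spatial position, the difference between the values of the two sequences is a non-constant quadratic polynomial, and so vanishes only on a null set. Uniqueness follows from the Mecke formula. \hfill$\Box$

\medskip
The next lemma will allow us to insert a large impulse.

\begin{lemma}\label{l:insert}
Let $\cW\subset\R\times\R^d\times(0,\infty)$ have intensity $m\leq1/4$. Let $G$ and $\cE$ be sets of configurations such that $\P[\Pi\in G]\geq1/2$, and $\omega\cup\{z\}\in\cE$ whenever $\omega\in G$ and $z\in\cW$. Then $\P[\Pi\in\cE]\geq m/4$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{l:insert}.}
By the Mecke formula, the probability that $\Pi$ has exactly one point $z$ in $\cW$ and that $\Pi\setminus\{z\}\in G$ equals $m\,\P[\Pi\in G,\ \Pi\cap\cW=\emptyset]\geq m(1/2-m)$. \hfill$\Box$

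\subsection{Duality between solutions and lineages}

In reversed time, the solution started from $W$ at time $T$ is the negative of
\begin{equation}\label{dual}
V^TW(p):=\sup_{y\in\R^d}\big\{L(p;T,y)-W(y)\big\}.
\end{equation}
We work with $v=0$; other velocities will follow by a shear. A sequence $(T_n,W_n)$ is \emph{flat} if
$$
T_n\to\infty\qquad\text{and}\qquad\sup_{y}\frac{|W_n(y)|}{T_n+|y|}\to0.
$$
An impulse $z$ \emph{catches} a bounded set $B\subset\R\times\R^d$ if its time is greater than all times in $B$ and there is $\delta>0$ such that every geodesic from $B$ to the cone $\{(T,y):T\geq1/\delta,\ |y|\leq\delta T\}$ visits $z$. This notion commutes with translations, since a translate of such a cone contains another one. We also write $z$ for the location of the impulse, and set $o:=(0,0)$.

\begin{lemma}\label{l:dual}
Consider a realisation for which the conclusions of Lemma~\ref{l:exist} hold, and suppose that:
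\begin{enumerate}
\item[(a)] every bounded set is caught by some impulse;
\item[(b)] for every flat sequence, bounded set $B$ and $\delta>0$, if $n$ is large then the supremum defining $V^{T_n}W_n(p)$ can be restricted to $|y|\leq\delta T_n$ for all $p\in B$.
\end{enumerate}
Then $\Psi(p):=\lim_{n\to\infty}\{L(p;n,0)-L(o;n,0)\}$ exists, and the following hold.
\begin{enumerate}
\item[(i)] The function $\Psi$ is continuous in space, its increments commute with translations, and $\Psi(p)=\max_y\{L(p;t,y)+\Psi(t,y)\}$ whenever $t$ exceeds the time of $p$.
\item[(ii)] For every flat sequence and bounded $B$, the function $V^{T_n}W_n-\Psi$ is constant on $B$ for all large $n$.
\item[(iii)] Any two semi-infinite geodesics with $\gamma(r)/r\to0$ eventually coincide. From every point there starts a semi-infinite geodesic, each initial segment of which extends to a geodesic ending at $(n,0)$ for all large $n$.
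\end{enumerate}
\end{lemma}

\noindent{\bf Proof of Lemma \ref{l:dual}.}
Let $z$ catch $B\cup\{o\}$. For $p$ in this set and $q$ in the corresponding cone, $L(p,q)=L(p,z)+L(z,q)$. Hence $\Psi=L(\cdot,z)-L(o,z)$ on $B$. By (b), for large $n$ and all $p\in B$,
$$
V^{T_n}W_n(p)=L(p,z)+\sup_{|y|\leq\delta T_n}\big\{L(z;T_n,y)-W_n(y)\big\},
$$
which gives (ii). At a fixed time, $L(\cdot,z)$ is locally the maximum of finitely many quadratic polynomials, so $\Psi$ is continuous in space. Also, $\Psi(p)-\Psi(p')=L(p,z)-L(p',z)$ for any $z$ that catches $\{p,p'\}$, so the increments commute with translations.

By (\ref{super}), $\Psi(p)\geq L(p;t,y)+\Psi(t,y)$ for every $y$. For the converse, let $z$ catch $\{p,(t,0)\}$ and let $y$ be the position at time $t$ of a geodesic from $p$ to $z$. For all large $n$,
$$
L(p;n,0)=L(p;t,y)+L(t,y;z)+L(z;n,0)\leq L(p;t,y)+L(t,y;n,0).
$$
This completes the proof of (i).

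For (iii), choose impulses $z_1,z_2,\ldots$ that catch the starting points in question and whose times increase to infinity. This is possible by applying (a) to larger and larger sets. A semi-infinite geodesic with $\gamma(r)/r\to0$ enters every cone, and so visits every $z_k$. By Lemma~\ref{l:exist}, two such geodesics coincide from $z_1$ onwards. For existence, follow a geodesic from $p$ to $z_1$, and then the geodesics from $z_k$ to $z_{k+1}$ for $k\geq1$. When $n$ is large, a geodesic from $p$ to $(n,0)$ visits $z_1,\ldots,z_k$. Its portion up to $z_k$ can therefore be replaced by that of our path without changing its value. \hfill$\Box$

\section{Proof of Theorem \ref{t:exp}}\label{s:exp}

The theorem rests on two estimates. The first concerns fixed end points.

\begin{prop}\label{p:point}
There is $\mu\in(0,\infty)$ such that, for every $\beta'\in(0,\beta)$ and all $t,\lambda>0$,
$$
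\P\big[L(t)-\mu t>\lambda t^\chi\big]\leq C\lambda^{-\beta'},\qquad\P\big[L(t)-\mu t<-\lambda t^\chi\big]\leq Ce^{-c\lambda^2}.
$$
\end{prop}

The second is uniform in the end points. Let $\kappa:=1/(2d+2)$, and let $Z(t)$ be the smallest number such that
\begin{equation}\label{defZ}
\big|\bL(s,x;s',y)-\mu(s'-s)\big|\leq Z(t)\,t^\chi\Big(1+\frac{|x|+|y|}{t^\xi}\Big)^{2-2\kappa}
\end{equation}
for all $x,y\in\R^d$ and all $s,s'\in[0,4t]$ with $s'-s\geq t/8$. Since $t^{2\xi}/t=t^\chi$ and $\kappa>0$, the error in (\ref{defZ}) grows more slowly in $x$ and $y$ than the kinetic cost.

\begin{prop}\label{p:unif}
For all $t,\lambda>0$, we have $\P[Z(t)>\lambda]\leq C/\lambda$.
\end{prop}

We first deduce the theorem, and prove the propositions afterwards. As $A_t$ has the law of $-L(t)$, the first assertion is contained in Proposition~\ref{p:point}.

For tightness, suppose that a geodesic from $(t,0)$ to $(2t,0)$ passes through $(r,x)$, and put $X:=|x|/t^\xi$. By (\ref{super}),
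$$
L(0,0;t,0)+L(t,0;2t,0)+L(2t,0;3t,0)\leq L(0,0;r,x)+L(r,x;3t,0).
$$
Both durations on the right lie in $[t,2t]$. Applying (\ref{defZ}) to the five terms gives $X^2/2\leq5Z(t)(1+X)^{2-2\kappa}$. Thus $D_t/t^\xi$ is tight by Proposition~\ref{p:unif}.

For the last assertion, choose $\lambda_0$ such that $G:=\{Z(t)\leq\lambda_0\}$ has probability at least $1/2$ for all $t$, and let
$$
\cW:=[t/4,3t/4]\times\{x:\lambda t^\xi<|x|<2\lambda t^\xi\}\times[Kt^\chi,\infty).
$$
On $G$ we have $L(t)\leq\mu t+\lambda_0t^\chi$. Also, $L(0,0;r,x)+L(r,x;t,0)\geq\mu t-K_1t^\chi$ for all $(r,x,w)\in\cW$, where $K_1$ depends only on $\lambda$ and $\lambda_0$. Take $K>K_1+\lambda_0+\lambda$. After an impulse in $\cW$ is added, every optimal loop visits it and has value greater than $\mu t+\lambda t^\chi$. The exponents satisfy
\begin{equation}\label{balance}
1+d\xi=\alpha\chi.
\end{equation}
By (\ref{tail}), the intensity of $\cW$ therefore lies between $c\lambda^dK^{-\alpha}$ and $C\lambda^dK^{-\alpha}$ for all $t\geq1$. We increase $K$ until it is at most $1/4$, and apply Lemma~\ref{l:insert}. Theorem~\ref{t:exp} follows. \hfill$\Box$

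\medskip
We now turn to Proposition~\ref{p:point}. The starting point is a form of Talagrand's inequality that needs no bound on the sizes of the impulses.

\begin{lemma}\label{l:tal}
For all $t,\sigma>0$ and $a\leq b$,
$$
\P[L(t)\leq a]\ \P\big[\text{some loop has }H(\gamma)\geq b\text{ and }\|\gamma\|\leq\sigma\big]\leq e^{-(b-a)^2/(4\sigma^2)}.
$$
\end{lemma}

\noindent{\bf Proof of Lemma \ref{l:tal}.}
For a subset $F$ of a finite product of probability spaces, let
$$
d_T(\omega,F):=\sup_{g\geq0,\ \sum_ig_i^2\leq1}\ \inf_{\omega'\in F}\ \sum_ig_i\ind_{\{\omega_i\neq\omega'_i\}}.
$$
Theorem~4.1.1 of \cite{Tal} gives $\P[F]\,\P[d_T(\cdot,F)\geq u]\leq e^{-u^2/4}$ for $u\geq0$. Cut $(0,t]$ into $2^n$ equal intervals, take as coordinates the restrictions of $\Pi$ to the corresponding slabs, and let $F:=\{L(t)\leq a\}$. Write $g_i(\gamma)$ for the total size of the impulses visited by $\gamma$ in the $i$-th slab. Let $E_n$ be the event that some loop has $H(\gamma)\geq b$ and $\sum_ig_i(\gamma)^2\leq\sigma^2$.

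Suppose that $\omega\in E_n$, with loop $\gamma$, and that $\omega'\in F$. Evaluating the same loop in $\omega'$ shows that $\sum_ig_i(\gamma)\ind_{\{\omega_i\neq\omega_i'\}}\geq b-a$. Hence $d_T(\omega,F)\geq(b-a)/\sigma$, and the claimed inequality holds for $E_n$. A path visits finitely many impulses, at distinct times, so the $E_n$ increase to the event in the statement. \hfill$\Box$

\medskip
Let $M(t)$ be a median of $L(t)$. To apply Lemma~\ref{l:tal} we must bound $\|\gamma\|$ for nearly optimal loops. As in the entropy-controlled percolation of Berger \& Torri (\cite{BT1}), we count the sequences of large impulses that a path of given energy can visit. The available bound on the whole kinetic energy, of order $t$, is too weak for this. Instead we use Lemma~\ref{l:tal} itself, after a shear, to control the energy of the polygon through the large impulses.

\begin{lemma}\label{l:squares}
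For all $t,\sigma>0$,
$$
\P\big[\text{some loop has }H(\gamma)\geq M(t)-\sigma\text{ and }\|\gamma\|>\sigma\big]\leq C(t^\chi/\sigma)^\beta.
$$
\end{lemma}

\noindent{\bf Proof of Lemma \ref{l:squares}.}
It suffices to bound the probability that some loop has $H(\gamma)\geq M(t)-\sigma$ and $\sigma<\|\gamma\|\leq2\sigma$, since we can then sum over the levels $2^j\sigma$, $j\geq0$. Let
$$
b:=\frac{1+3d/4}{\alpha}.
$$
The upper bound on $\alpha$ in (\ref{tail}) says precisely that $b>1/2$. We may therefore define $a_N:=c\sigma N^{-b}$, with $c$ chosen so that $\sum_Na_N^2=\sigma^2$.

Since $\|\gamma\|>\sigma$, there is $N$ such that $w_N>a_N$. The $N$ largest impulses visited by $\gamma$ have total size at most $\sqrt N\|\gamma\|\leq2\sigma\sqrt N$. After they are removed from $\Pi$, the loop still satisfies
\begin{equation}\label{removed}
H(\gamma)\geq M(t)-3\sigma\sqrt N,\qquad\|\gamma\|\leq2\sigma.
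\end{equation}
By the Mecke formula, the probability of interest is at most
\begin{equation}\label{mecke}
\sum_{N\geq1}\bar\nu(a_N)^N\int\P\big[\text{some loop through all the }(t_i,x_i)\text{ satisfies (\ref{removed})}\big]\prod_{i=1}^Ndt_i\,dx_i,
\end{equation}
where the integral is over $0<t_1<\cdots<t_N<t$ and $x_i\in\R^d$.

Fix these points and let $\pi$ be the polygonal loop through them. If $\gamma$ passes through them, then $\gamma-\pi$ vanishes at both ends of each interval on which $\dot\pi$ is constant. Consequently,
$$
I(\gamma)=I(\pi)+I(\gamma-\pi).
$$
Now apply the shear by $\pi$. The probability in (\ref{mecke}) is at most the probability that some loop has $H\geq M(t)+I(\pi)-3\sigma\sqrt N$ and $\|\cdot\|\leq2\sigma$. By Lemma~\ref{l:tal} with $a=M(t)$, this is at most
$$
2\exp\Big(-\frac1{16}\big(I(\pi)/\sigma-3\sqrt N\big)_+^2\Big)\leq2e^{7N}\exp\big(-I(\pi)\sqrt N/\sigma\big),
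$$
where we used $x_+^2/16\geq x\sqrt N-4N$. By (\ref{gauss}) with $\theta=\sqrt N/\sigma$, the $N$-th term of (\ref{mecke}) is at most
$$
\Big(C\,\frac{N^{b\alpha}}{\sigma^{\alpha}}\cdot\frac{t^{1+d/2}\sigma^{d/2}}{N^{1+3d/4}}\Big)^N=\big(C(t^\chi/\sigma)^\beta\big)^N.
$$
If $C(t^\chi/\sigma)^\beta\leq1/2$, we sum the geometric series. Otherwise the lemma is trivial. \hfill$\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{p:point}.}
We begin with concentration about the median. Let $\lambda\geq1$, $\e:=1-\beta'/\beta$ and $\sigma:=\lambda^{1-\e}t^\chi$. Distinguishing whether or not an optimal loop has $\|\gamma\|>\sigma$, we obtain from Lemmas~\ref{l:squares} and~\ref{l:tal} that
\begin{equation}\label{up}
\P\big[L(t)\geq M(t)+\lambda t^\chi\big]\leq C\lambda^{-\beta'}+2e^{-\lambda^{2\e}/4}\leq C\lambda^{-\beta'}.
\end{equation}
Next, take $\sigma=\lambda_1t^\chi$ with $\lambda_1$ so large that the bound in Lemma~\ref{l:squares} is at most $1/4$. With probability at least $1/4$, some loop then has $H(\gamma)\geq M(t)$ and $\|\gamma\|\leq\sigma$. Lemma~\ref{l:tal} gives
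\begin{equation}\label{down}
\P\big[L(t)\leq M(t)-\lambda t^\chi\big]\leq4e^{-\lambda^2/(4\lambda_1^2)}.
\end{equation}
Since $\beta>1+d/2$, the mean $m(t):=\E L(t)$ is finite and $|m(t)-M(t)|\leq Ct^\chi$. It is positive and superadditive, so $f(t):=m(t)/t$ converges to $\mu:=\sup f\in(0,\infty]$. It remains to show that
\begin{equation}\label{mean}
f(t)\geq\mu-Ct^{\chi-1}\qquad\text{for all }t>0,
\end{equation}
which also implies that $\mu<\infty$. In the spirit of Alexander (\cite{Ale97}), we prove an approximate converse to superadditivity.

Since $\chi<1$, we can fix $\delta\in(0,1)$ such that $2^{\chi-1}+\delta^\chi<1$. Fix also $\beta'\in(1+d/2,\beta)$, and set $\Delta:=m((1+\delta)t)-m(\delta t)$. For $j\in\Z^d$, let $Y_j$ be the supremum of $\bL(0,0;t,x)$ over the open ball of radius $t^\xi$ centred at $jt^\xi/\sqrt d$. These balls cover $\R^d$, and by shear invariance the $Y_j$ all have the same law.

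On the event $\{Y_0>a\}$, choose $x$ with $|x|<t^\xi$ and $\bL(0,0;t,x)>a$, using only the impulses up to time $t$. Given those impulses, $\bL(t,x;(1+\delta)t,0)\geq M(\delta t)$ with probability at least $1/2$. The two kinetic corrections add up to at most $t^\chi/\delta$. Hence
$$
\P[Y_0>a]\leq2\,\P\big[L((1+\delta)t)>a+M(\delta t)-t^\chi/\delta\big],
$$
and (\ref{up}) yields $\P[Y_j>\Delta+\lambda t^\chi]\leq C(1+\lambda)^{-\beta'}$ for $\lambda\geq0$. In the $j$-th ball, $|x|^2/(2t)\geq(|j|^2/(4d)-1)t^\chi$. Therefore
\begin{align*}
\E\sup_xL(0,0;t,x)&\leq\Delta+t^\chi+\sum_{j}\E\Big(Y_j-\Delta-\frac{|j|^2t^\chi}{4d}\Big)_+\\
&\leq\Delta+Ct^\chi\sum_j(1+|j|^2)^{1-\beta'}\leq\Delta+Ct^\chi.
\end{align*}
Splitting an optimal loop of duration $2t$ at time $t$, and using time reversal for its second half, we find that $m(2t)\leq2\Delta+Ct^\chi$. With $s=(1+\delta)t$, this reads
\begin{equation}\label{rec}
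f(s)\geq\frac1{1+\delta}\,f\Big(\frac{2s}{1+\delta}\Big)+\frac\delta{1+\delta}\,f\Big(\frac{\delta s}{1+\delta}\Big)-Cs^{\chi-1}.
\end{equation}

Let $(s_n)$ be the Markov chain, started from $s$, which at each step is multiplied by $2/(1+\delta)$ with probability $1/(1+\delta)$, and by $\delta/(1+\delta)$ otherwise. Then
$$
\E s_n^{\chi-1}=\varrho^ns^{\chi-1},\qquad\text{where }\varrho:=\frac{2^{\chi-1}+\delta^\chi}{(1+\delta)^\chi}<1.
$$
In particular $s_n\to\infty$ a.s. Iterating (\ref{rec}) gives $f(s)\geq\E f(s_n)-Cs^{\chi-1}/(1-\varrho)$, and (\ref{mean}) follows from Fatou's Lemma. Thus $|M(t)-\mu t|\leq Ct^\chi$, and (\ref{up}) and (\ref{down}) give the proposition. \hfill$\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{p:unif}.}
We use chaining for the lower bound and extension of paths for the upper bound, as is usual in last-passage percolation (see e.g. \cite{BSS}). Fix $\sigma\geq t^\chi$, and call $[-t,5t]\times\{|x|\leq\sqrt{\sigma t}\}$ the \emph{tube}. We claim that, with probability at least $1-Ct^\chi/\sigma$,
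\begin{equation}\label{chain}
L(p,q)\geq\mu(s'-s)-C\sigma
\end{equation}
for all $p=(s,x)$ and $q=(s',y)$ in the tube with $s'-s\geq t/8$.

For $k\geq6$, consider the grid with time mesh $2^{-k}t$ and space mesh $2^{-k\xi}\sqrt{\sigma t}$. Let $p_k$ be the grid point whose time lies in $[s+2^{-k}t,s+2^{1-k}t)$ and whose position is nearest to $x$. Define $q_k$ symmetrically, with time in $(s'-2^{1-k}t,s'-2^{-k}t]$. The times of the $p_k$ decrease to $s$, and those of the $q_k$ increase to $s'$.

Call $(p_{k+1},p_k)$ and $(q_k,q_{k+1})$ \emph{links of level $k$}, and count $(p_6,q_6)$ as a link of level $6$. A link of level $k$ has duration between $c2^{-k}t$ and $C2^{-k}t$, and its kinetic correction $\bL-L$ is at most $C2^{-k\chi}\sigma$. As $p$ and $q$ vary, at most $C2^{k(1+d\xi)}$ links of level $k$ arise. By Proposition~\ref{p:point}, outside an event of probability
$$
\sum_{k\geq6}C2^{k(1+d\xi)}\exp\big(-c2^{k\chi}\sigma^2/t^{2\chi}\big)\leq Ct^\chi/\sigma,
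$$
the value of $\bL$ on every link of every level $k$ is at least $\mu$ times its duration, minus $2^{-k\chi/2}\sigma$. Straight segments show that $L(p,p_k)$ and $L(q_k,q)$ are at least $-C2^{-k\chi}\sigma$. We apply (\ref{super}) along $p,p_k,\ldots,p_6,q_6,\ldots,q_k,q$ and let $k\to\infty$ to obtain (\ref{chain}).

Now suppose in addition that $s,s'\in[0,4t]$. By (\ref{super}),
$$
L(p,q)\leq L(-t,0;5t,0)-L(-t,0;p)-L(q;5t,0).
$$
The first term is at most $6\mu t+\sigma$ with probability at least $1-Ct^\chi/\sigma$, by Proposition~\ref{p:point} with $\beta'=1$. The other two are controlled by (\ref{chain}). Since $0\leq\bL(p,q)-L(p,q)\leq16\sigma$, we conclude that, with probability at least $1-Ct^\chi/\sigma$,
\begin{equation}\label{tube}
\big|\bL(p,q)-\mu(s'-s)\big|\leq C_1\sigma
\end{equation}
for all such $p,q$ in the tube. By shear invariance, the same holds for the tube of radius $\sqrt{\sigma t}$ about any fixed affine path.

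Finally, let $\lambda\geq1$, let $K\in\{1,2,4,\ldots\}$, and take $\sigma=\lambda K^{2-2\kappa}t^\chi$, so that $\sqrt{\sigma t}\geq K^{1-\kappa}t^\xi$. If $|x|+|y|\leq Kt^\xi$, the line through $p$ and $q$ has intercept at most $CKt^\xi$ and slope at most $CKt^{\xi-1}$. Discretising both, we find $CK^{2d\kappa}$ tubes such that each of these pairs lies in one of them. The probability that (\ref{tube}) fails in one of these tubes is at most
$$
\frac{CK^{2d\kappa}}{\lambda K^{2-2\kappa}}=\frac C{\lambda K}.
$$
Sum over $K$, and for each pair use the smallest $K\geq1+(|x|+|y|)/t^\xi$. This shows that $Z(t)\leq4C_1\lambda$ with probability at least $1-C/\lambda$. \hfill$\Box$

\section{Coalescence of lineages}\label{s:coal}

In this section we verify the hypotheses of Lemma~\ref{l:dual} and prove Theorems~\ref{t:1F1S} and~\ref{t:coal}. For $t\geq1$, define a box and a cone by
$$
Q_t:=[0,t/4]\times\{|x|\leq t^\xi\},\qquad\Gamma_t:=\{(T,y):T\geq2t,\ |y|\leq t^{\xi-1}T\}.
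$$
Let $\cE_t$ be the event that a single impulse, with time in $[t/2,t]$, is visited by every geodesic from $Q_t$ to $\Gamma_t$. The key step is the following analogue of the scale-free chance of coalescence found in \cite{BEV}.

\begin{prop}\label{p:catch}
We have $\inf_{t\geq1}\P[\cE_t]>0$. Moreover, almost surely, every bounded set is caught by some impulse.
\end{prop}

Its proof requires the lineages to pass within reach of the large impulse, however distant their end points are. Set
$$
R(t):=\sum_{k\geq0}2^{-k\kappa(1-\xi)}\sqrt{1+Z(2^kt)}.
$$
By Proposition~\ref{p:unif}, $\E R(t)\leq C$ for all $t$. The Borel--Cantelli Lemma then shows that, almost surely,
\begin{equation}\label{BC}
Z(2^k)\leq k^2\quad\text{and}\quad R(2^k)\leq k^2\qquad\text{for all large }k.
\end{equation}

\begin{lemma}\label{l:loc}
Let $t\geq1$. Every geodesic $\gamma$ from $Q_t$ to a point $(T,y)$ with $T\geq2t$ satisfies
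$$
\Big|\frac{\gamma(r)}r\Big|^\kappa\leq\Big|\frac yT\Big|^\kappa+CR(t)\,t^{-\kappa(1-\xi)}\qquad\text{for all }r\in[t/2,t].
$$
\end{lemma}

We take this lemma for granted while proving the proposition.

\medskip
\noindent{\bf Proof of Proposition \ref{p:catch}.}
Let $G$ be the set of configurations for which the conclusions of Lemma~\ref{l:exist} hold, $Z(t)\leq\lambda_0$ and $R(t)\leq\lambda_0$. We choose $\lambda_0$, independently of $t$, so that $G$ has probability at least $1/2$. Consider a configuration in $G$, points $p\in Q_t$ and $q\in\Gamma_t$, and a geodesic $\gamma$ between them. By Lemma~\ref{l:loc}, the points $p':=(t/2,\gamma(t/2))$ and $q':=(t,\gamma(t))$ lie within distance $(1+C\lambda_0)^{1/\kappa}t^\xi$ of the time axis. Hence (\ref{defZ}) provides a constant $K_1$, depending only on $\lambda_0$, such that
$$
L(p';r,x)+L(r,x;q')\geq L(p',q')-K_1t^\chi
$$
whenever $r\in[5t/8,7t/8]$ and $|x|\leq t^\xi$.

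Take $K>\max(K_1,1)$, and add an impulse $z$ belonging to
$$
\cW:=[5t/8,7t/8]\times\{|x|\leq t^\xi\}\times[Kt^\chi,\infty).
$$
Rerouting $\gamma$ through $z$ between $p'$ and $q'$ produces a path whose value exceeds the old value of $L(p,q)$. Paths that avoid $z$ keep their old values. Thus, in the new configuration, every geodesic from $p$ to $q$ visits $z$. This holds for all $p$ and $q$ at once, so the new configuration belongs to $\cE_t$. By (\ref{tail}) and (\ref{balance}), the intensity of $\cW$ lies between $cK^{-\alpha}$ and $CK^{-\alpha}$. Fixing $K$ large and applying Lemma~\ref{l:insert}, we obtain $\wp:=\inf_{t\geq1}\P[\cE_t]>0$.

With probability at least $\wp$, the event $\cE_{2^k}$ occurs for infinitely many $k$. In that case, every bounded subset of $[0,\infty)\times\R^d$ is caught. By translation invariance, for each $n$ the event that every bounded subset of $[-n,\infty)\times\R^d$ is caught also has probability at least $\wp$. These events decrease with $n$, so their intersection has probability at least $\wp$. The intersection is invariant under translations, and $\Pi$ is ergodic. It therefore has probability one. \hfill$\Box$

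\medskip
\noindent{\bf Proof of Lemma \ref{l:loc}.}
Let $p=(s,x)\in Q_t$ be the starting point of $\gamma$, and suppose first that $T\in[2t,4t]$. Write $\ell$ for the affine path from $p$ to $(T,y)$, and put $X:=|\gamma(r)|/t^\xi$ and $Y:=|y|/t^\xi$. We have
$$
L(p;T,y)=L(p;r,\gamma(r))+L(r,\gamma(r);T,y).
$$
Apply (\ref{defZ}) to the three terms. The multiples of $\mu$ cancel, and the kinetic terms combine to give
$$
\frac12\Big(\frac1{r-s}+\frac1{T-r}\Big)|\gamma(r)-\ell(r)|^2\leq3Z(t)\,t^\chi(2+X+Y)^{2-2\kappa}.
$$
Now $r-s\leq t$ and, since $s\geq0$, we have $|\ell(r)|\leq|x|+r|y|/T$. Consequently,
$$
X\leq1+\frac rT\,Y+\sqrt{6Z(t)}\,(2+X+Y)^{1-\kappa}.
$$
In terms of the rescaled velocities $a:=tX/r$ and $b:=tY/T$, this implies
$$
a\leq b+C\sqrt{1+Z(t)}\,(1+a+b)^{1-\kappa}.
$$
If $a>\max(b,1)$, then $a^\kappa-b^\kappa\leq(a-b)a^{\kappa-1}\leq C\sqrt{1+Z(t)}$. Otherwise $a^\kappa\leq b^\kappa+1$. In either case,
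\begin{equation}\label{step}
\Big|\frac{\gamma(r)}r\Big|^\kappa\leq\Big|\frac yT\Big|^\kappa+C\sqrt{1+Z(t)}\ t^{-\kappa(1-\xi)}.
\end{equation}

For general $T$, put $t_k:=2^kt$ and choose $n$ with $T\in[2t_n,4t_n)$. We may assume that $n\geq1$. Note that $Q_t\subset Q_{t_k}$, and that initial segments of $\gamma$ are geodesics. Apply (\ref{step}) at scale $t_n$ with $r=t_n$. Then, for $k=n-1,\ldots,0$, apply it at scale $t_k$ to the segment ending at time $t_{k+1}$, taking $r=t_k$ if $k\geq1$ and the given $r$ if $k=0$. Adding these inequalities proves the lemma. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorems \ref{t:1F1S} and \ref{t:coal}.}
We work on the almost sure event on which the conclusions of Lemma~\ref{l:exist} and Proposition~\ref{p:catch} hold, and on which (\ref{BC}) holds for $\Pi$ and all its translates by integer times. In the estimates below we may then assume that starting points have non-negative times.

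Hypothesis (a) of Lemma~\ref{l:dual} is Proposition~\ref{p:catch}. To check (b), take a flat sequence and a bounded set $B$. Let $t$ be the power of $2$ with $T_n\in[2t,4t)$, and write $\rho:=|y|/t$. For $p=(s,x)\in B$ and large $n$, the error in (\ref{defZ}) for $L(p;T_n,y)$ is at most
$$
CZ(t)\big(t^\chi+t^{1-2\kappa(1-\xi)}\rho^{2-2\kappa}\big)=o(t)(1+\rho^2),
$$
by (\ref{BC}). By flatness, $|W_n(y)|=o(t)(1+\rho)$. Hence, uniformly in $p\in B$ and $y\in\R^d$,
$$
L(p;T_n,y)-W_n(y)\leq\mu(T_n-s)-t\rho^2/16+o(t)(1+\rho^2).
$$
At $y=0$ the left-hand side equals $\mu(T_n-s)+o(t)$. When $n$ is large, every $y$ with $|y|>\delta T_n$ therefore does worse than $y=0$. This proves (b), and Lemma~\ref{l:dual} applies.

Let $\gamma$ be the semi-infinite geodesic constructed in part (iii) of that lemma. Its initial segments extend to geodesics ending on the time axis. Lemma~\ref{l:loc} with $y=0$, together with (\ref{BC}), shows that $\gamma(r)/r\to0$. Thus part (iii) gives Theorem~\ref{t:coal} for $v=0$.

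Next we show that $\Psi$ is sublinear in space. Fix $s$, let $|x|$ be large, and let $t$ be the smallest power of $2$ with $t^\xi\geq|x|$. Let $p,p'$ be the points $(s,x)$ and $(s,0)$, in either order. By Lemma~\ref{l:loc} and (\ref{BC}), for $n\geq2t$ a geodesic from $p'$ to $(n,0)$ passes through a point $(t,y)$ with $|y|\leq t^\xi(\log t)^C$. Using (\ref{super}) and then (\ref{defZ}),
$$
L(p';n,0)-L(p;n,0)\leq L(p';t,y)-L(p;t,y)\leq t^\chi(\log t)^C.
$$
Letting $n\to\infty$, we obtain
\begin{equation}\label{sublin}
|\Psi(s,x)-\Psi(s,0)|\leq|x|^{\chi/\xi}(\log|x|)^C\qquad\text{for large }|x|.
\end{equation}
Here $\chi/\xi=(d+2)/(\alpha+1)<1$.

We now return to the original direction of time and set $U_0(t,x):=-\Psi(-t,x)$. Part (i) of Lemma~\ref{l:dual} and (\ref{sublin}) give the first statement of Theorem~\ref{t:1F1S} for $v=0$.

For general $v$, let tildes denote the objects built from the image of $\Pi$ under $(t,x,w)\mapsto(t,x-vt,w)$. This process has the same law as $\Pi$, and
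$$
A(s,y;t,x)=\widetilde A(s,y-vs;t,x-vt)+v\cdot(x-y)-\tfrac12|v|^2(t-s).
$$
One-sided minimisers with velocity $v$ correspond to those with velocity $0$ for the sheared process, which completes the proof of Theorem~\ref{t:coal}. The function
$$
U_v(t,x):=\widetilde U_0(t,x-vt)+v\cdot x-\tfrac12|v|^2t
$$
satisfies the first statement of Theorem~\ref{t:1F1S}. Furthermore,
$$
S^{s,t}W(x)=\widetilde S^{s,t}\widetilde W(x-vt)+v\cdot x-\tfrac12|v|^2(t-s),
$$
where $\widetilde W(y):=W(y+vs)-v\cdot(y+vs)$. Suppose that $T_n\to\infty$ and
\begin{equation}\label{vflat}
\e_n:=\sup_y\frac{|W_n(y)-v\cdot y|}{T_n+|y|}\longrightarrow0.
\end{equation}
With $s=-T_n$, the sequence $(T_n,\widetilde W_n)$ is then flat. By part (ii) of Lemma~\ref{l:dual}, the function $(t,x)\mapsto S^{-T_n,t}W_n(x)-U_v(t,x)$ is constant on any given bounded set for all large $n$. This holds almost surely for all such sequences simultaneously.

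A fixed $W\in\HH_v$ satisfies (\ref{vflat}) along every sequence $T_n\to\infty$, which gives the second statement. For the third, take $T_n=n$ and $W_n=V(-n,\cdot)-V(-n,0)$. These functions have a common law on $\HH_v$, so $\e_n\to0$ in probability, and hence almost surely along a subsequence. Since $S^{-n,t}W_n=V(t,\cdot)-V(-n,0)$, the function $V-U_v$ is constant on every bounded set, and so is constant. \hfill$\Box$

\end{document}
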